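# Growth of multivariate rational series: a minimax theorem, an algorithm for contributing points, and the period problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the coefficients of rational functions in any number of variables, with arbitrary singularities. We prove that the topological minimax bound for their exponential growth is sharp in every real direction, under an explicit algebraic condition. We show that every rational function has finitely many growth regimes. We give an algorithm for the contributing critical points and their integer multiplicities, for every denominator. Finally, we prove that finding the leading asymptotics of an arbitrary rational function is Turing equivalent to deciding equality of Kontsevich–Zagier periods.

## 1. Introduction

Let $\mathbb T=(\mathbb C^*)^d$ and $\mathcal R=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$. Fix $0\ne Q\in\mathcal R$ and put
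$$V=\{Q=0\}\subset\mathbb T,\qquad M=\mathbb T\setminus V,\qquad \mathcal A=\mathcal R[1/Q].$$
Fix a torus $T=\{|z_j|=\text{const}\}\subset M$. The Laurent coefficients of $F\in\mathcal A$ on $T$ are
$$a_k(F)=\Lambda(z^{-k}F),\qquad\text{where}\quad \Lambda(F)=\frac1{(2\pi i)^d}\int_TF\,\frac{dz}{z}.$$
Taylor series correspond to small $T$.

For $0\neq r\in\mathbb R^d$ let $h_r(z)=-\sum r_j\log|z_j|$ and $M_{<b}=M\cap\{h_r<b\}$. The *neighbourhood exponential rate* and the *minimax height* are
$$\beta_F(r)=|r|\limsup_{\substack{|k|\to\infty\\ k/|k|\to r/|r|}}\frac{\log|a_k(F)|}{|k|},\qquad c(r)=\inf_{C\sim T}\ \max_C h_r .$$
Here $C$ ranges over integer cycles homologous to $T$ in $M$. Cauchy's estimate gives $\beta_F\le c$.

Analytic combinatorics in several variables [PWM] pushes $T$ downward and writes it, modulo low chains, as a sum $\sum k_\sigma\tau_\sigma$ of cycles attached to critical points $\sigma\in V$. The points with $k_\sigma\ne0$ are called *contributing*.

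### Previous results

Algorithms for the contributing points were known in three settings:

- smooth critical points on the boundary of the domain of convergence (Melczer–Salvy [MS]);
- smooth $V$ with $d=2$ (DeVries–van der Hoeven–Pemantle [DHP]);
- real hyperplane arrangements (Baryshnikov–Melczer–Pemantle [BMP1]).

The authors of [BMP1] note that no algorithm is known for general rational functions, and call the problem "perhaps even undecidable".

In [BMP2] they prove that the decomposition exists when there are no stationary points at infinity; see also [Gi]. In [BMP3] they show that the rate can drop unexpectedly at quadratic cone points. They also recover an integer $k_\sigma$ there by numerical analytic continuation. That method needs a known nonzero local contribution. Without one, it meets the open *connection problem* of deciding whether a numerically computable constant vanishes.

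### New results

Let $\mathcal D=\mathcal R\langle\theta_1,\dots,\theta_d\rangle$, where $\theta_j=z_j\partial/\partial z_j$. Call $F$ **full** if $\mathcal DF=\mathcal A$.

**Theorem A (minimax).** *If $F$ is full, then $\beta_F(r)=c(r)$ for every real $r\neq0$. This applies to every $G/Q$ in lowest terms when $V$ is smooth. For arbitrary $Q$ it applies to $Q^{-m}$ whenever $m\ge\max(1,d-1)$. In particular $c(r)=\max_{F\in\mathcal A}\beta_F(r)$.*

Some hypothesis on $F$ is necessary, by the lacuna phenomenon of [BMP3]. Proposition 2 gives a formula valid for every $F$, which leads to the next theorem.

**Theorem B (finitely many regimes).** *For every $F\in\mathcal A$, the function $\beta_F$ is definable in the real exponential field $\mathbb R_{\exp}$. There are finitely many disjoint open cones, with dense union in $\mathbb R^d$, on each of which either $\beta_F=-\infty$ or $\beta_F(r)=h_r(\sigma(r))$. Here $\sigma(r)\in V$ is a critical point depending analytically and algebraically on $r$.*

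In algorithmic statements, all coefficients and the radii of $T$ are algebraic, and $r\in\mathbb Z^d\setminus\{0\}$. For $\sigma\in V$ and a small open ball $B$ about $\sigma$, define the local Morse group
$$L_\sigma=H_d\big(B\cap M,\ B\cap M_{<h_r(\sigma)};\ \mathbb Z\big).$$

**Theorem C (contributing points).** *For arbitrary $Q$ and $T$:*

*(a) The number $e^{c(r)}$ is algebraic and can be computed exactly. Hence so can $e^{\beta_F(r)}$ for full $F$.*

*(b) If $r$ avoids a computable finite union of hyperplanes, then for $b\ll0$ there is a finite decomposition $H_d(M,M_{<b})\cong\bigoplus_\sigma L_\sigma$. The points $\sigma$, the groups $L_\sigma$ and the components of $[T]$ are computable.*

At a nondegenerate smooth or transverse multiple point, $L_\sigma\cong\mathbb Z$ and the component of $[T]$ is $k_\sigma$. In the excluded directions, the proof still computes a decomposition indexed by critical values, including those at infinity.

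It remains to decide whether a contribution vanishes for one particular $F$. Recall that a *real period* is an absolutely convergent integral of a rational function over a semialgebraic set, both defined over $\mathbb Q$ [KZ].

**Theorem D (universality).** *Given a real period $p$, one can compute $m\in\mathbb N$, a function $F\in\mathbb Q(z_1,\dots,z_d)$ regular at $0$, a nonempty open cone $U\subset\mathbb R_{>0}^d$, and $\vartheta<1$ such that the Taylor coefficients of $F$ satisfy*
$$a_k(F)=\pi^{-m}p+O(\vartheta^{|k|})\qquad(k\in U\cap\mathbb Z^d).$$

**Theorem E (equivalence).** *The following problems are Turing equivalent.*

- **(P)** *Decide whether a given period is zero.*
- **(R)** *Given $F,T,r$, compute the algebraic number $\limsup_n|a_{nr}|^{1/n}$.*
- **(N)** *Given $F,T,r$, compute the algebraic number $e^{\beta_F(r)}$.*
- **(L)** *Given $F,T,r$, either report that $a_{nr}=0$ for large $n$, or find*
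$$a_{nr}=n^{q}(\log n)^{j}\Big(\sum_i C_i\alpha_i^{-n}+o(\rho^{-n})\Big).$$
*Here $q\in\mathbb Q$, $j\in\mathbb N$, the sum is finite and nonempty, the $\alpha_i$ are distinct algebraic numbers of modulus $\rho$, and the $C_i\ne0$ are computable to any precision.*

*The equivalence persists if (R), (N) and (L) are restricted to Taylor series over $\mathbb Q$ and to the directions of Theorem C(b).*

Problem (P) is Problem 1 of [KZ], and it is open. It is well known to be decidable if the period conjecture of [KZ] holds. So the connection problem for rational diagonals is decidable under that conjecture, and cannot be solved without solving (P). Theorems A–E themselves are unconditional. We make no claim that the algorithms are practical.

Several ideas have antecedents. Section 2 combines Martineau's carriers of analytic functionals with the use of Grothendieck's theorem in [ABG]. Section 3 uses logarithmic forms as in [Hu], and Pham's decomposition along paths from critical values. Section 4 uses the treatment of volumes in [LMS]. Related representations of periods and of connection constants are due to Ayoub [Ay] and Fischler–Rivoal [FR].

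### Standard results used

**(T1)** [Gr] Let $j:M\to\mathbb T$ be the inclusion. The complex of meromorphic forms on $\mathbb T$ with poles on $V$ is naturally quasi-isomorphic to $Rj_*\mathbb C$. The forms $F\,dz/z$ with $F\in\mathcal A$ span $H^d(M;\mathbb C)$.

**(T2)** (Bernstein, Kashiwara; see [HTT].) Every $\mathcal D$-submodule of $\mathcal A$ is holonomic. The cohomology sheaves of its analytic de Rham complex are local systems of finite rank on the strata of an algebraic stratification.

**(T3)** [JK] A nonconstant regular function on a smooth irreducible affine variety over $\overline{\mathbb Q}$ is a locally trivial fibration outside a computable finite set of algebraic numbers.

**(T4)** [BPR] Quantifier elimination, compatible triangulation and local conic structure are effective for semialgebraic sets. Hence one can compute the integer homology of semialgebraic pairs, the maps induced by inclusions, and the classes of semialgebraic cycles.

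**(T5)** [De, Ka, La] Let $g,w\in\overline{\mathbb Q}[x_1,\dots,x_n,t]$, and let $\gamma$ be a compact $n$-cycle in $\{w(\cdot,t_0)\neq0\}$. The *period function* $J(t)=\int_\gamma (g/w)\,dx$ satisfies a computable linear differential equation over $\overline{\mathbb Q}(t)$. Its branches have moderate growth and quasi-unipotent local monodromy at every point of $\mathbb P^1$.

## 2. The minimax theorem

**Lemma 1.** *A fraction $F=G/Q$ in lowest terms is full if at each $p\in V$ one of the following holds.*

1. *$V$ has normal crossings at $p$, and $G$ does not vanish identically on the intersection of the local branches. This is automatic at smooth points.*
2. *$d\geq2$, $G(p)\ne0$, and each irreducible factor of $Q$ through $p$ has multiplicity at least $d-1$.*

*Proof.* By faithful flatness, it suffices to check generation on analytic stalks. It is clear away from $V$.

In case 1, choose coordinates with $V=\{x_1\cdots x_s=0\}$. Multiply $F$ by a monomial to obtain $g/(x_1\cdots x_s)$, where $g$ is $G$ times a unit. Differentiate in the remaining variables until the numerator is nonzero at $p$, and divide by that numerator. This gives $1/(x_1\cdots x_s)$, which generates.

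In case 2, the stalk contains $f^{1-d}$, where $f$ is a reduced equation of $V$. All roots of the Bernstein–Sato polynomial $b$ of $f$ exceed $-d$ [Sa]. The functional equation $b(s)f^s=P(s)f^{s+1}$ at $s=-d,-d-1,\dots$ gives all lower powers of $f$. ∎

Now let $F\in\mathcal A$ be arbitrary. Put $N=\mathcal DF$, and let $\mathcal P$ be the analytic de Rham complex of $N$, in degrees $0,\dots,d$. Write $\operatorname{Log}z=(\log|z_j|)_j$. For $\rho>|b|/|r|$ set
$$K=K(r,b,\rho)=\{z\in\mathbb T:\ h_r(z)\le b,\ |\operatorname{Log}z|\le\rho\}.$$
This compact set is connected, has nonempty interior, and has a basis of Stein neighbourhoods. It may meet $V$.

Cohomology on a compact set commutes with direct limits. Applying Cartan's Theorem B to the finitely generated $\mathcal R$-submodules of $N$ therefore shows that $N^{\rm an}$ has no higher cohomology on $K$, and that
$$N(K):=\Gamma(K,N^{\rm an})=\mathcal O(K)\otimes_{\mathcal R}N\ \subset\ \mathcal O(K)[1/Q].$$
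Consequently
$$\mathcal H(K):=N(K)\Big/\sum_j\theta_jN(K)=\mathbb H^d(K,\mathcal P).$$
This space is finite dimensional by (T2). Say that $K$ **carries** $\Lambda$ if $\Lambda|_N$ factors through the natural map $N\to\mathcal H(K)$.

**Proposition 2.** *For every $F\in\mathcal A$ and every real $r\neq0$,*
$$\beta_F(r)=\inf\{b:\ K(r,b,\rho)\text{ carries }\Lambda\text{ for some }\rho\}.$$

*Proof.* Normalize $|r|=1$, and write $\|\cdot\|_K$ for the supremum norm.

*Suppose $\beta_F(r)<b$.* Take $s>|b|$ and $\rho=|b|+2s$. For a unit vector $u$, the point $x=-br+s(r-u)$ lies in $\operatorname{Log}K$, and
$$-u\cdot x=b+(s-b)(1-u\cdot r).$$
This is always at least $b$. It tends to infinity with $s$, uniformly for $u$ outside any neighbourhood of $r$.

For large $k$ with direction near $r$ we have $|a_k(F)|\le e^{b|k|}$. In all directions $a_k(F)$ grows at most exponentially. Taking $u=k/|k|$ and fixing a large $s$, we obtain $|a_k(F)|\le C\|z^{-k}\|_K$ for all $k\in\mathbb Z^d$.

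Operators in $\mathcal D$ act on coefficients by shifts and by multiplication by polynomials. Hence each $F'\in N$ satisfies a bound
$$|\Lambda(z^kF')|\le C'(1+|k|)^{m}\|z^k\|_K .$$
On the other hand, each $g=\sum g_kz^k\in\mathcal O(K)$ satisfies $|g_k|\,\|z^k\|_K=O(e^{-\varepsilon|k|})$ for some $\varepsilon>0$, by Cauchy's estimate. Thus
$$\lambda(g\otimes F')=\sum_kg_k\Lambda(z^kF')$$
converges absolutely. It is $\mathcal R$-balanced, so it defines a functional on $N(K)$ extending $\Lambda|_N$. Moreover
$$\lambda\big(\theta_j(g\otimes F')\big)=\sum_kg_k\Lambda\big(\theta_j(z^kF')\big)=0.$$
So $K$ carries $\Lambda$.

*Suppose $K$ carries $\Lambda$.* Let $E$ be the Banach space of bounded holomorphic functions on $W=\{h_r<b+\varepsilon,\ |\operatorname{Log}z|<\rho+\varepsilon\}$. We claim that the map $E\to\mathcal H(K)$, $g\mapsto[gF]$, is continuous.

Choose a countable spanning set $F_1,F_2,\dots$ of $N$, and a decreasing basis $W_m$ of connected neighbourhoods of $K$. Let $B_m$ consist of the sums $\sum_{i\le m}f_iF_i$ with $f_i$ bounded and holomorphic on $W_m$, with the quotient norm. These Banach spaces exhaust $N(K)$. Convergence in $B_m$ implies locally uniform convergence on $\operatorname{int}K\setminus V$.

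Choose $g_1,\dots,g_l\in E$ such that the $[g_iF]$ form a basis of the image of $E$. The spaces
$$Z_m=\Big\{(g,\kappa,\psi)\in E\times\mathbb C^l\times B_m^d:\ \Big(g-\sum\kappa_ig_i\Big)F=\sum\theta_j\psi_j\Big\}$$
are closed, and their projections cover $E$. By Baire's theorem and the open mapping theorem, one projection $Z_m\to E$ is surjective and open. Since $g$ determines $\kappa$, we get $|\kappa|\le C\|g\|_E$. This proves the claim.

It follows that $|a_k(F)|\le C\sup_W|z^{-k}|$. Since $\operatorname{Log}W$ is bounded, $\beta_F(r)\le b+\varepsilon$. ∎

**Proof of Theorem A.** The listed functions are full by Lemma 1. Let $F$ be full and let $\beta_F(r)<b$. We show that $c(r)\le b$.

By Proposition 2, some $K\subset\{h_r<b\}$ carries $\Lambda$. Since $N=\mathcal A$, (T1) factors the map $N\to\mathcal H(K)$ as
$$\mathcal A\twoheadrightarrow H^d(M;\mathbb C)\to H^d(M_{<b};\mathbb C)\to\mathcal H(K).$$
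So $[T]$ annihilates the kernel of the middle arrow. By duality, $[T]$ comes from $H_d(M_{<b};\mathbb C)$, and hence from $H_d(M_{<b};\mathbb Q)$. Thus a positive multiple of $[T]$ is represented by an integer cycle $C\subset M_{<b}$.

To remove the multiple we use the Andreotti–Frankel argument. Embed $M$ as a closed submanifold of an affine space with coordinates $x$, and put
$$\psi=e^{m(h_r-b)}+\varepsilon|x-x_0|^2 .$$
For large $m$, small $\varepsilon$ and generic $x_0$, this is a strictly plurisubharmonic Morse exhaustion with $\psi<1$ on $C$. Choose a regular value $v<1$ with $C\subset\{\psi\le v\}$, and note that $\{\psi\le v\}\subset M_{<b}$.

All Morse indices of $\psi$ are at most $d$, so $H_d(M,\{\psi\le v\};\mathbb Z)$ is torsion free. The image of $[T]$ in this group is torsion, hence zero. So $T$ is homologous to an integer cycle in $M_{<b}$. ∎

## 3. Critical points

### Non-resonant directions

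Choose a smooth projective compactification $\overline M$ of $M$ with simple normal crossing boundary $E=\bigcup E_i$, such that $z$ extends to a morphism $\mu:\overline M\to(\mathbb P^1)^d$. For algebraic input this is effective [Vi]. Put $v_i=(\operatorname{ord}_{E_i}z_j)_j\in\mathbb Z^d$. Call $r$ **non-resonant** if $r\cdot v_i\ne0$ whenever $v_i\ne0$.

The form $\eta=\sum r_j\,dz_j/z_j$ is a section of $\Omega^1_{\overline M}(\log E)$, with residue $r\cdot v_i$ along $E_i$. Let $r$ be non-resonant. Then the zero set $Z$ of $\eta$ misses every $E_i$ with $v_i\neq0$, so $\mu(Z)\subset\mathbb T$. Since $Z$ is projective and misses $M$,
$$\operatorname{Crit}(r):=\mu(Z)$$
is a finite subset of $V$. Its elements are critical points of $h_r$ in the usual sense, for any stratification that makes $\mu$ a stratified submersion. We call their heights *critical heights*.

Let $\chi:\overline M\to[0,1]$ be smooth and vanish near $Z$. Using a Hermitian metric, form the section $\xi=\chi\,\eta^\sharp/\|\eta\|^2$ of the logarithmic tangent bundle, so that $\eta(\xi)=\chi$. The real vector fields defined by $\xi$ and $i\xi$ are tangent to $E$. Their flows are therefore complete and preserve $M$. They change $\sum r_j\log z_j$ at rates $\chi$ and $i\chi$. In particular, the first flow decreases $h_r$ at rate $\chi$.

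For $r\in\mathbb Z^d$, put $\varphi=z^r:M\to\mathbb C^*$, so that $h_r=-\log|\varphi|$.

**Lemma 3.** *Let $r\in\mathbb Z^d$ be non-resonant.*

*(a) The map $\varphi$ is a locally trivial fibration over $\mathbb C^*\setminus\varphi(\operatorname{Crit}(r))$.*

*(b) If $[b,b')$ contains no critical height, then $H_*(M_{<b'},M_{<b})=0$.*

*(c) If $(b,b+\varepsilon]$ contains no critical height, inclusion induces an isomorphism*
$$\bigoplus_{\sigma\in\operatorname{Crit}(r),\ h_r(\sigma)=b}L_\sigma\ \cong\ H_d(M_{<b+\varepsilon},M_{<b}).$$

*Proof.* For (a) and (b), take $\chi=1$ outside the preimages of sufficiently small balls about $\operatorname{Crit}(r)$. The two flows trivialize $\varphi$ near any given non-critical value. The first flow pushes any given compact chain of $M_{<b'}$ into $M_{<b}$, and it preserves $M_{<b}$.

For (c), take disjoint balls $B_\sigma(\delta)$ about all critical points, within the range of the local conic structure. Choose $\delta$ so small that:

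- balls with centre of height less than $b$ lie in $\{h_r<b\}$;
- balls with centre of height $b$ lie in $\{h_r<b+\varepsilon\}$;
- the other balls lie in $\{h_r>b+\varepsilon\}$.

Let $X_\delta$ be the union of $M_{<b}$ with the sets $B_\sigma(\delta)\cap M$ for $h_r(\sigma)=b$. By excision, $H_d(X_\delta,M_{<b})=\bigoplus L_\sigma$.

Take $\chi=0$ over the balls of radius $\delta/4$, and $\chi=1$ outside those of radius $\delta/2$. Since $\overline M$ is compact, there is $\tau>0$ such that no trajectory starting in a ball $B_\sigma(\delta/2)$ leaves $B_\sigma(\delta)$ within time $\tau$. Let $0<\varepsilon'<\min(\varepsilon,\tau)$. The time-$\tau$ flow maps $M_{<b+\varepsilon'}$ into $X_\delta$, because each trajectory either loses height $\tau$ or meets a ball of radius $\delta/2$.

Choose $\delta'<\delta/4$ with $X_{\delta'}\subset M_{<b+\varepsilon'}$. Consider, in homology relative to $M_{<b}$, the maps
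$$X_{\delta'}\hookrightarrow M_{<b+\varepsilon'}\xrightarrow{\ \text{flow}\ }X_\delta\hookrightarrow M_{<b+\varepsilon}.$$
Both two-step composites are homotopic to inclusions. The first is an isomorphism by the conic structure, and the second by (b). So all three maps are isomorphisms. ∎

For any $r\in\mathbb Z^d\setminus\{0\}$, let $\Sigma\subset\mathbb C^*$ be a finite set outside which $\varphi$ is a locally trivial fibration. For algebraic input it is computable by (T3). For non-resonant $r$ we take $\Sigma=\varphi(\operatorname{Crit}(r))$.

**Proof of Theorem C.** (a) The inclusion $M_{<b}\subset M_{<b'}$ is a homotopy equivalence unless $[b,b')$ contains a value $-\log|\alpha|$ with $\alpha\in\Sigma$. So $c(r)$ is one of these values or is $-\infty$.

Choose levels $b_0<\dots<b_m$, with $e^{b_i}$ rational, that strictly interlace these values. By (T4) we can test whether $[T]$ comes from $H_d(M_{<b_i})$ for each $i$. This determines $c(r)$.

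(b) Choose small disjoint closed discs $\Delta_\alpha$ about the points $\alpha\in\Sigma$. Join a point $t_\alpha\in\partial\Delta_\alpha$ to the circle $|t|=e^{-b_0}$ by a polygonal arc along which $|t|$ increases. Choose the arcs disjoint from one another and from the other discs.

The region $|t|>e^{-b_i}$ deformation retracts onto the union of $\{|t|\ge e^{-b_0}\}$ with the discs it contains and their arcs. The retraction can be chosen so that no moving point meets $\Sigma$. Lifting it and using excision gives
$$H_*(M_{<b_i},M_{<b_0})\cong\bigoplus_{|\alpha|>e^{-b_i}}H_*\big(\varphi^{-1}(\Delta_\alpha),\varphi^{-1}(t_\alpha)\big),$$
compatibly with increasing $i$. This holds for every $r$. It splits the height filtration, so
$$H_d(M,M_{<b_0})\cong\bigoplus_iH_d(M_{<b_i},M_{<b_{i-1}}).$$
For non-resonant $r$, Lemma 3 identifies the right side with $\bigoplus_\sigma L_\sigma$. Every map used is induced by inclusions of explicit semialgebraic pairs, or is the inverse of such a map. By (T4), these maps and the components of $[T]$ are computable. ∎

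The arcs fix the convention by which local cycles are continued downward. The highest nonzero components of $[T]$ do not depend on this convention, and their height is $c(r)$.

### Arbitrary numerators

**Lemma 4.** *Let $F\in\mathcal A$ and $r\in\mathbb Z^d\setminus\{0\}$. For $k\in\mathbb Z^d$, the radius of convergence $\rho_k$ of $D_k(t)=\sum_{n\ge0}a_{nr+k}(F)t^n$ is either $\infty$ or $|\alpha|$ for some $\alpha\in\Sigma$. Moreover*
$$\beta_F(r)=\max_k(-\log\rho_k).$$

*Proof.* For small $t$,
$$D_k(t)=\frac1{(2\pi i)^d}\int_T\frac{z^{-k}F}{1-t/\varphi}\,\frac{dz}z .$$
Isotopies of $\mathbb C^*$ supported in small discs missing $\Sigma$ lift to $M$. So $D_k$ continues along every path in $\mathbb C^*\setminus\Sigma$. Locally the continuation is the same integral, taken over a compact cycle in $M\setminus\varphi^{-1}(t)$ that does not depend on $k$. This proves the first statement.

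Take $\rho<\min_k\rho_k$ such that the circle $|t|=\rho$ misses $\Sigma$. Finitely many such cycles suffice on this circle. Hence $|D_k|\le CB^{|k|}$ there, with $B$ and $C$ independent of $k$, and so
$$|a_{nr+k}|\le CB^{|k|}\rho^{-n}.$$
Lattice points whose direction tends to that of $r$ have the form $nr+k$ with $|k|=o(n)$. Therefore $\beta_F(r)\le-\log\rho$. The opposite inequality is immediate. ∎

**Proof of Theorem B.** The sets $K_s$, with $s=(r,b,\rho)$, form a definable family in the o-minimal structure $\mathbb R_{\exp}$ [Wi]. By definable triviality [vdD, Ch. 9], the parameter space is a finite union of cells $S$ over each of which the family is a product $K_{s_0}\times S$, compatibly with the strata of (T2).

Pull $\mathcal P$ back to this product. Its cohomology sheaves are locally constant on each $\{z\}\times S$, and $S$ is homeomorphic to a Euclidean space. By [KS, Prop. 2.7.8] the complex is a pullback from $K_{s_0}$. So restriction to each slice is an isomorphism on hypercohomology.

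The maps $N\to\mathcal H(K_s)$, for $s\in S$, all factor through the hypercohomology of the product. They therefore have the same kernel. Thus the set of $s$ for which $K_s$ carries $\Lambda$ is a union of cells. By Proposition 2, $\beta_F$ is definable.

By Lemmas 3(a) and 4,
$$\beta_F(r)\in\{-\infty\}\cup h_r(\operatorname{Crit}(r))$$
for all rational non-resonant $r$. The definable set where this fails has empty interior, so it is nowhere dense.

Finally, over the non-resonant directions, the relation $\sigma\in\operatorname{Crit}(r)$ is semialgebraic with finite fibres. Away from a nowhere dense cone, it is a finite union of graphs of analytic algebraic maps. A cell decomposition of the unit sphere, according to which branch gives $\beta_F$, completes the proof. ∎

## 4. Periods

Let $\Bbbk$ be $\mathbb Q(i)$ or $\overline{\mathbb Q}$. A **cube integral** over $\Bbbk$ is the integral over $[0,1]^n$ of a rational function over $\Bbbk$ whose denominator has no zero on the closed cube. Sums and products of cube integrals are cube integrals, and so is $\pi=\int_0^14\,dx/(1+x^2)$.

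Let $\mathcal C_\Bbbk$ be the ring of numbers $\pi^{-a}I$, with $a\in\mathbb N$ and $I$ a cube integral. An oracle for (P) decides whether an element given in this form is zero, by testing the real and imaginary parts of $I$.

Let $J=\int_\gamma(g/w)\,dx$ be a period function over $\Bbbk$, given by a semialgebraic cycle at a rational $t_0>0$. Put $Y_t=\{x:w(x,t)\neq0\}$. By (T3), the family $Y_t$ is locally trivial outside a computable finite *exceptional set*. Assume this set has no point with $0<|t|\le t_0$.

From the order and the indicial equation of the operator in (T5), we compute $e$ and $l$ such that
$$J(s^e)=\sum_{j=0}^lu_j(s)(\log s)^j.\tag{1}$$
Here the $u_j$ are holomorphic for $0<|s|^e\le t_0$ and meromorphic at $0$.

**Lemma 5.** *Every Laurent coefficient of every $u_j$ can be computed as an element of $\mathcal C_\Bbbk$.*

*Proof.* Take a rational $s_0>0$ with $s_0^e<t_0$. Let $\Gamma$ be the square with vertices $s_0,is_0,-s_0,-is_0$, starting at $s_0$. Let $\ell(s)$ be the branch of $\log s$ along $\Gamma$ that starts real. Let $J_m(s)$ be the continuation of $J(s^e)$ along $\Gamma$ after $m$ full turns. Then
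$$J_m=\sum_ju_j\,(\ell+2\pi im)^j.$$
By Lagrange interpolation, each $u_j$ is an explicit combination of $J_0,\dots,J_l$ with coefficients in $\mathbb Q[\ell,(2\pi i)^{\pm1}]$. By Cauchy's formula, it suffices to treat the integrals $\int_\Gamma s^a\ell(s)^bJ_m(s)\,ds$.

Consider the path of continuation: first from $t_0$ to $s_0^e$, then $l+1$ times along the image of $\Gamma$. By local triviality and compactness, it has a subdivision at rational parameter values with the following property. To each piece is attached a piecewise linear cycle, with vertices in $\mathbb Q(i)^n$, that lies in $Y_t$ throughout the piece. Consecutive cycles are homologous in their common fibre, and the first is homologous to $\gamma$. These conditions are decidable by (T4), so enumeration finds such data.

On each piece, $J_m(s)$ is a sum of integrals of $g/w$ over fixed simplices. Also $\ell(s)$ is a sum of integrals of $ds'/s'$ over segments avoiding $0$. Parametrizing the simplices and segments polynomially by cubes gives cube integrals. ∎

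**Lemma 6.** *Every real period can be computed as an element of $\mathcal C_{\mathbb Q(i)}$.*

*Proof.* By [VS, §2], a real period is effectively a difference of volumes of two compact semialgebraic sets. Let $S\subset\mathbb R^n$ be one of them. By quantifier elimination we may describe it over $\mathbb Q$.

Let $q$ be the product of the squares of the nonzero polynomials in this description. Then $S\cap\{q>0\}$ is a union of components of $\{q>0\}$. So for small $t>0$, the set $S_t=S\cap\{q\ge t\}$ is compact, with smooth boundary contained in $\{q=t\}$. Stokes' theorem and Leray's residue formula give
$$\operatorname{vol}S_t=\int_{\partial S_t}x_1\,dx_2\cdots dx_n=\frac1{2\pi i}\int_{\operatorname{Tube}(\partial S_t)}\frac{x_1\,\partial_1q}{q-t}\,dx .$$
The tube is the semialgebraic cycle $\{x+\delta\zeta\nabla q(x):x\in\partial S_t,\ |\zeta|=1\}$ for small $\delta$, and the same tube serves for all nearby $t$. A suitable $t_0$ and $\delta$ are computable by (T3) and (T4).

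Thus $2\pi i\operatorname{vol}S_t$ is a period function. It has the finite limit $2\pi i\operatorname{vol}S$ as $t\to0^+$. This limit must be the constant coefficient of $u_0$ in (1). Apply Lemma 5. ∎

Write $\langle\Phi\rangle$ for the mean of $\Phi$ over the unit torus.

**Lemma 7.** *Given a real period $p$, one can compute $m\in\mathbb N$ and Laurent polynomials $G,P$ over $\mathbb Q$ such that $0\le P<1$ on the unit torus and*
$$\pi^{-m}p=\Big\langle\frac G{1-P}\Big\rangle .$$

*Proof.* By Lemma 6, $p=\pi^{-a}\int_{[0,1]^n}R$ for a cube integral over $\mathbb Q(i)$. Adding dummy variables, assume $n\ge a$, and put $m=n-a$.

For angles $\alpha,\alpha'$, let
$$v=(\sin\alpha,\ \sin\alpha',\ 1+\cos\alpha+\cos\alpha'),\qquad \omega=|v|^2>0.$$
The map $v/\sqrt\omega$ from the two-torus to the sphere has degree $-1$. Indeed, the south pole has the single preimage $(\pi,\pi)$, where the Jacobian is $-1$. By Archimedes' theorem on the area of spherical zones, every continuous $f$ satisfies
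$$-\Big\langle f\Big(\frac12+\frac{v_3}{2\sqrt\omega}\Big)\frac{\det(v,\partial_\alpha v,\partial_{\alpha'}v)}{\omega^{3/2}}\Big\rangle=\frac1\pi\int_0^1f .$$
Applying this in each variable of $R$ gives
$$\pi^{-m}p=\big\langle\Psi(y,\sqrt{\omega_1},\dots,\sqrt{\omega_n})\big\rangle .$$
Here $y$ ranges over a $2n$-torus, and $\Psi\in\mathbb Q(i)(y,w)$ has no pole on the graph $w_j=\sqrt{\omega_j(y)}$.

We now remove the square roots. Choose a rational $\delta$ with $0<\delta<\frac12\min\sqrt\omega$ such that $\Psi$ has no pole when all $|w_j-\sqrt{\omega_j}|\le2\delta$. Choose Laurent polynomials $q_j$ over $\mathbb Q(i)$ with $|q_j-\sqrt{\omega_j}|<\delta/2$ on the torus. Both choices can be found by enumeration and (T4). Put $w_j=q_j+\delta\zeta_j$ with $|\zeta_j|=1$. Cauchy's formula gives
$$\pi^{-m}p=\Big\langle\Psi(y,w)\prod_j\frac{2w_j\,\delta\zeta_j}{w_j^2-\omega_j}\Big\rangle .$$
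The integrand is now rational over $\mathbb Q(i)$, with no pole on the unit $3n$-torus.

Since the mean is real, we may average the integrand with its coefficientwise conjugate. This gives a function over $\mathbb Q$, whose denominator $W$ has no zero on the torus. Multiply numerator and denominator by $W$ evaluated at the inverses of the variables. The denominator becomes $|W|^2>0$ on the torus. Scale it to be at most $1$, and call it $1-P$. ∎

**Proof of Theorem D.** Take $G$ and $P$ from Lemma 7, in variables $y_1,\dots,y_s$. Choose $L\ge1$ such that all their exponents are at least $-L$. Put
$$\Phi(y,t)=\frac{tG(y)}{1-tP(y)},\qquad t=x_0(x_1\cdots x_s)^L,\qquad y_i=\frac{(1-t)x_i}{1-x_i},$$
and define
$$F(x_0,\dots,x_s)=\frac{\Phi(y,t)}{(1-t)\prod_{i=1}^s(1-x_i)} .$$
Both $tG(y)$ and $tP(y)$ are regular and vanish at $x=0$. So $F$ is regular at the origin.

For $k\in\mathbb N^s$, let $b_{n,k}$ be the coefficient of $F$ at the index $(n,Ln+k_1,\dots,Ln+k_s)$. Equivalently, it is the coefficient of $t^nx_1^{k_1}\cdots x_s^{k_s}$. For fixed $t$ we have
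$$\frac1{x_i}=1+\frac{1-t}{y_i},\qquad \frac{dx_i}{x_i(1-x_i)}=\frac{dy_i}{y_i}.$$
Fix small circles $|x_i|=\varepsilon$. For sufficiently small $t$, their images in the $y$ variables can be deformed to unit circles without meeting a pole. Hence
$$\sum_nb_{n,k}t^n=\frac{g_k(t)}{1-t},\qquad g_k(t)=\Big\langle\Phi(y,t)\prod_i\Big(1+\frac{1-t}{y_i}\Big)^{k_i}\Big\rangle .$$

Choose a rational $\rho\in(1,2)$ with $\rho\max P<1$. Then $g_k$ is holomorphic on $|t|\le\rho$, where $|g_k|\le C\,4^{k_1+\dots+k_s}$. At $t=1$ the product equals $1$, so $g_k(1)=\pi^{-m}p$ for every $k$. Moving the contour past the pole at $t=1$ gives
$$b_{n,k}=\pi^{-m}p+O\big(4^{k_1+\dots+k_s}\rho^{-n}\big).$$
Choose a rational $\delta>0$ with $4^\delta<\rho$. The inequalities $k_i>0$ and $\sum k_i<\delta n$ define the required open cone. ∎

**Proof of Theorem E.** The numbers in (R) and (N) are algebraic by Lemma 4. Clearly a solution of (L) gives a solution of (R). It remains to give three reductions.

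*(P) reduces to each of (R) and (N).* Take $F$ and $U$ from Theorem D, and a non-resonant $r\in U\cap\mathbb Z^d$. Both rates equal $1$ if $p\neq0$. Both are less than $1$ if $p=0$. This reduction uses only Taylor series over $\mathbb Q$ and non-resonant directions.

*(L) reduces to (P).* By the formula in Lemma 4, $D(t)=\sum a_{nr}t^n$ is $(2\pi i)^{-d}$ times a period function. Compute its differential equation and exceptional set. Examine the nonzero exceptional points in order of increasing modulus.

Suppose $D$ is known to be holomorphic in $|t|<|\alpha|$. Transport $T$ inside this disc to a point near $\alpha$, by the enumeration in Lemma 5. Substitute $t=\alpha(1-t')$. Lemma 5 then expresses every coefficient of the local expansion of $D$ at $\alpha$ as an element of $\mathcal C_{\overline{\mathbb Q}}$.

The formal solutions of the differential equation that have the form (1) make up a finite-dimensional space. Frobenius's method computes a basis of it over $\overline{\mathbb Q}$, and also the subspace of power series in $t'$. Finitely many coefficients determine a solution. So $D$ is holomorphic at $\alpha$ exactly when finitely many explicit elements of $\mathcal C_{\overline{\mathbb Q}}$ vanish. The oracle decides this.

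If no exceptional point is singular, then $D$ is entire and of moderate growth, so it is a polynomial. Otherwise we obtain all singularities on its circle of convergence.

At each such singularity, use the oracle to find the first nonzero term $C\,t'^{\kappa}(\log t')^j$ that is not holomorphic. Here terms are ordered by increasing $\kappa$, then by decreasing $j$. By the transfer theorems [FS, Ch. VI], this term contributes a computable nonzero multiple of
$$\alpha^{-n}n^{-\kappa-1}(\log n)^{j'},\qquad j'=\begin{cases}j,&\kappa\notin\mathbb N,\\ j-1,&\kappa\in\mathbb N,\end{cases}$$
and the later terms contribute less. Keeping the largest contributions solves (L).

*(N) reduces to (R).* By homogeneity and a unimodular monomial change of variables, assume $r=(0,\dots,0,1)$, and write $z=(x,t)$. By Lemma 4, we need the largest exponential rate among the sequences $(a_{(-k,n)})_{n\geq0}$, for $k\in\mathbb Z^{d-1}$. By inverting subsets of the $x_i$, it suffices to treat $k\in\mathbb N^{d-1}$.

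Let $F'=F/(x_1\cdots x_{d-1})$, and let $\mathcal W$ be the Weyl algebra in $(x,t)$. The module $\mathcal WF'$ is holonomic and has a computable presentation. The Oaku–Takayama integration algorithm [SST, Ch. 5] computes an integer $m$ such that
$$\mathcal WF'\Big/\sum_i\partial_{x_i}\mathcal WF'$$
is generated over $\mathbb C[t]\langle\partial_t\rangle$ by the classes of $x^jF'$ with $j_1+\dots+j_{d-1}\le m$.

Integrate over the $x$-torus. Every series $\sum_{n\in\mathbb Z}a_{(-k,n)}t^n$ is then a sum of polynomial differential operators applied to the finitely many series indexed by these $j$. Such operators do not increase the exponential rate as $n\to+\infty$. So finitely many instances of (R) determine $\beta_F(r)$. ∎
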